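\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,total={6in,8.6in}]{geometry}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assump}[thm]{Assumption}
\newcommand{\ee}{\mathbb E}
\newcommand{\rr}{\mathbb R}
\newcommand{\GG}{\mathbb G}
\newcommand{\bone}{\mathbf 1}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\ii}{\mathrm i}
\numberwithin{equation}{section}

\begin{document}

\title{Semiparametric efficiency of the rank likelihood}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rank likelihood is the probability of the observed ranks in a model with unknown marginal distributions. It is free of nuisance parameters and is widely used for Bayesian inference in copula models. It is also an integral of growing dimension, and little is known about the large-sample behaviour of its maximiser and of its posterior distribution.

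We show that the rank likelihood is locally asymptotically normal, with the semiparametrically efficient score and information, in every copula or transformation model that is differentiable in quadratic mean. No smoothness of the copula is required. Under an identifiability condition we obtain a Bernstein--von Mises theorem, and hence an efficient rank-based estimator without smoothing parameters. Under a further moment condition the maximum rank likelihood estimator is efficient. For smooth copulas the results extend to the likelihood of Hoff (2007) for mixed continuous and ordinal data. In particular, they hold in regular Gaussian copula models whose margins have finitely many atoms.

The proofs identify conditioning on the ranks with an orthogonal projection in the Gaussian limit.
\end{abstract}

\maketitle

\textit{Keywords and Phrases: Rank likelihood; Copulas; Transformation models; Local asymptotic normality; Bernstein--von Mises theorem.}

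\section{Introduction}\label{sec1}

Many statistical models describe the dependence between variables by a parameter $\theta$ and leave the scale of each variable unspecified. In a semiparametric copula model the observations have copula $C_\theta$ and unknown margins. In a linear transformation model, an unknown increasing function of the response equals $\theta^\top W+\varepsilon$, where $W$ is a covariate and $\varepsilon$ has a known distribution. In both cases the law of the ranks depends on $\theta$ only. This suggests basing inference on the \textit{rank likelihood}
\begin{equation}\label{ranklik}
L_n(\theta)=\text{probability under $\theta$ of the observed ranks, given the covariates}.
\end{equation}
For the proportional hazards model, \eqref{ranklik} is Cox's partial likelihood (Kalbfleisch and Prentice, 1973). Pettitt (1982) and Doksum (1987) proposed it for other error distributions. Hoff (2007) introduced it for copula models, extended it to tied observations, and gave a Gibbs sampler for its posterior. In general $L_n$ has no product form. The question is whether it nevertheless behaves like an ordinary likelihood, and whether it loses information.

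Partial answers are available. Bickel and Ritov (1997) proved local asymptotic normality of the ranks in transformation models under regularity conditions, and Gu, Wu and Huang (2014) studied the maximiser in such models. Hoff, Niu and Wellner (2014) proved local asymptotic normality for Gaussian copulas with continuous margins, where the least favourable margins are normal (Klaassen and Wellner, 1997). For other models, their criterion assumes that the least favourable log-likelihood ratio has a rank-measurable approximation. The general theory of Hallin and Werker (2003) rests on a hypothesis of the same kind; see also Le Cam and Yang (1988).

Concerning estimation in copula models, the pseudo-likelihood estimator of Genest, Ghoudi and Rivest (1995) is rank-based but in general inefficient (Genest and Werker, 2002). The sieve estimator of Chen, Fan and Tsyrennikov (2006) is efficient, but it is not rank-based and requires smooth marginal densities. Segers, van den Akker and Werker (2014) constructed an efficient rank-based one-step estimator for Gaussian copulas with continuous margins. For Hoff's posterior, Murray et al.\ (2013) proved a consistency result. To our knowledge, local asymptotic normality for general copulas has remained open. Even for Gaussian copulas, we know of no proof that the maximiser of \eqref{ranklik} is efficient or that the posterior is asymptotically normal. In the present paper we settle these three questions.

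A related calculation appears in Azadkia and Dette (2026). To compute the local power of a kernel estimator of Chatterjee's coefficient, they condition the likelihood ratio of the full sample on the ranks and analyse the result by projections onto Hermite chaoses. Their expansion is at independence, where the ranks are independent of the order statistics. We also condition on the ranks, but at an arbitrary distribution. There the conditional law is no longer explicit, but in the limit conditioning still acts as a projection (Remark~\ref{rem:chaos}).

Our first contribution is to identify this projection. A normalised sum of independent variables is asymptotically a function of the ranks if and only if its summand is orthogonal to all scores of marginal transformations. This holds for every joint distribution, with or without a density. The difficulty is to produce enough marginal transformations. We construct them from a weak first-order differential equation, and never solve the Sturm--Liouville system that usually describes the least favourable margins (Bickel et al., 1993, Section~4.7). Local asymptotic normality then follows from differentiability in quadratic mean alone.

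Our second contribution is a Bernstein--von Mises theorem for the rank likelihood, together with the efficiency of its maximiser. The conditions are of the same form as in parametric models. In particular, no derivatives of the copula density with respect to its arguments appear.

Our third contribution concerns ties. Hoff's extended rank likelihood is not the likelihood of a statistic, because it treats the random sizes of the tied groups as fixed. We prove the same results for it when the copula is smooth and the margins have finitely many atoms. This covers binary, ordinal, zero-inflated and continuous variables in any combination.

\section{The rank likelihood and its local asymptotic normality}\label{sec2}

Let $X=(W,Y)$, where $W\in\rr^q$ is a covariate, possibly constant, and $Y=(Y_1,\dots,Y_p)$ takes values in a product of open intervals. Let $\{P_\theta:\theta\in\Theta\}$ be a family of laws of $X$, with $\Theta\subset\rr^k$ open.

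\begin{assump}\label{a:marg}
We have $P_\theta(dw,dy)=\mu(dw)K_\theta(w,dy)$, where $\mu$ does not depend on $\theta$ and the kernel is measurable in $(\theta,w)$. The distribution function $F_{\theta,j}$ of $Y_j$ is continuous and strictly increasing on the $j$th interval.
\end{assump}

Let $X_1,\dots,X_n$ be i.i.d.\ with law $P=P_{\theta_0}$. We observe $W_i$ and $\psi_j(Y_{ij})$, where $\psi_1,\dots,\psi_p$ are unknown and strictly increasing. Let $R_{ij}$ be the rank of $Y_{ij}$ among $Y_{1j},\dots,Y_{nj}$. Let $\cR_n$ be the $\sigma$-algebra generated by $R=(R_{ij})$ and $\mathbf W=(W_1,\dots,W_n)$. The rank likelihood is
\[
L_n(\theta)=P_\theta^n(R=r\mid\mathbf W)\big|_{r=R}.
\]
We denote by $C_\theta$ the law of $(W,F_{\theta,1}(Y_1),\dots,F_{\theta,p}(Y_p))$ under $P_\theta$.

Applying the fixed maps $F_{\theta_0,j}$ changes neither $L_n$ nor $C_\theta$. We therefore assume that $Y\in(0,1)^p$ has uniform margins under $P$, and we write $U$ in place of $Y$. Expectations, inner products and $o_P$-terms refer to $P$. We write $L^2_0$ for the centred functions in $L^2(P)$, and $\GG_ng=n^{-1/2}\sum_{i=1}^ng(X_i)$ for $g\in L^2_0$. A path $(Q_t)$ of laws \textit{has score} $s\in L_0^2$ if
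\[
\int\Bigl(\sqrt{dQ_t}-\sqrt{dP}-\frac t2s\sqrt{dP}\Bigr)^2=o(t^2),\qquad t\downarrow0 .
\]

\begin{assump}\label{a:dqm}
There is $\ell\in(L^2_0)^k$ such that, as $h\to0$,
\[
\int\Bigl(\sqrt{dP_{\theta_0+h}}-\sqrt{dP}-\frac12h^\top\ell\sqrt{dP}\Bigr)^2=o(|h|^2).
\]
\end{assump}

Let $\cM$ be the group of maps $\varphi(w,u)=(w,\varphi_1(u_1),\dots,\varphi_p(u_p))$, where the $\varphi_j$ are increasing homeomorphisms of $(0,1)$. The nuisance tangent set $\cT$ is the set of all scores of paths $P\circ\varphi_t^{-1}$ with $\varphi_t\in\cM$. Let $\cJ$ be the class of functions
\[
J(w,u)=\beta(w)\prod_{j=1}^pJ_j(u_j),\qquad \beta\text{ bounded and measurable},\quad J_j\in C^2[0,1].
\]
A sequence of random variables is \textit{asymptotically $\cR_n$-measurable} if it differs from an $\cR_n$-measurable sequence by $o_P(1)$. Our first main result determines the sums with this property.

\begin{thm}\label{thm:proj}
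Suppose that Assumption~\ref{a:marg} holds.

{\rm(a)} The set $\cT$ is a closed linear space. It consists of those $s\in L_0^2$ for which, with $A_j(v)=\ee[s\bone\{U_j\le v\}]$,
\begin{equation}\label{weak}
\ee\Bigl[sJ+\sum_{j=1}^pA_j(U_j)\,\partial_jJ\Bigr]=0\qquad\text{for all }J\in\cJ .
\end{equation}

{\rm(b)} For $g\in L^2_0$, the sequence $\GG_ng$ is asymptotically $\cR_n$-measurable if and only if $g\perp\cT$.
\end{thm}

Let $\ell^*$ be the componentwise projection of $\ell$ onto $\cT^\perp$, and put
\[
I^*=\ee[\ell^*\ell^{*\top}],\qquad \Delta_n=\GG_n\ell^* .
\]
By Lemmas~\ref{lem:flow} and~\ref{lem:comp} below, every $h^\top\ell+s$ with $s\in\cT$ is the score of a path $P_{\theta_0+th}\circ\varphi_t^{-1}$. Thus $\ell^*$ and $I^*$ are the efficient score and the efficient information of the semiparametric model for the full data.

\begin{thm}\label{thm:lan}
Suppose that Assumptions~\ref{a:marg} and~\ref{a:dqm} hold. Then, for every sequence $h_n\to h\in\rr^k$,
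\begin{equation}\label{lan}
\log\frac{L_n(\theta_0+h_n/\sqrt n)}{L_n(\theta_0)}=h^\top\Delta_n-\frac12h^\top I^*h+o_P(1).
\end{equation}
\end{thm}

\begin{remark}[Conditioning on the ranks as a chaos projection]\label{rem:chaos}
In the limit, the exponentials $\exp(\GG_ng-\|g\|^2/2)$ are the generating functions of the Hermite chaoses. The operator in Mehler's identity acts on them by replacing $g$ with $\rho g$. By \eqref{lan}, conditioning on the ranks acts by replacing $g$ with its projection onto $\cT^\perp$. For a bivariate Gaussian copula at independence, $\cT$ consists of the additive functions and $\ell^*=\ell$. This is the base point of Azadkia and Dette (2026), and Theorem~\ref{thm:proj} then reduces to the classical asymptotic representation of rank statistics (H\'ajek and \v Sid\'ak, 1967).
\end{remark}

\section{Efficient estimation}\label{sec3}

If $I^*$ is non-singular, an estimator $\hat\theta_n$ is regular and asymptotically efficient if and only if
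\begin{equation}\label{eff}
\sqrt n(\hat\theta_n-\theta_0)=(I^*)^{-1}\Delta_n+o_P(1);
\end{equation}
see van der Vaart (1998, Sections~25.3 and~25.4). To pass from \eqref{lan} to \eqref{eff}, we need $\theta_0$ to be identifiable.

\begin{assump}\label{a:ident}
The matrix $I^*$ is non-singular, and weak convergence $C_{\theta_r}\to C_{\theta_0}$ implies $\theta_r\to\theta_0$.
\end{assump}

\begin{thm}\label{thm:bvm}
Suppose that Assumptions~\ref{a:marg}, \ref{a:dqm} and~\ref{a:ident} hold. Let $\pi$ be a probability density on $\Theta$ that is continuous and positive at $\theta_0$. Let $\Pi_n$ be the law of $\sqrt n(\theta-\theta_0)$ when $\theta$ has density proportional to $\pi L_n$. Then
\[
\bigl\|\Pi_n-\mathcal N\bigl((I^*)^{-1}\Delta_n,(I^*)^{-1}\bigr)\bigr\|_{\rm TV}=o_P(1).
\]
In particular, the coordinatewise posterior median satisfies \eqref{eff}.
\end{thm}

For the maximiser we use a moment condition in the spirit of Ibragimov and Has'minskii (1981).

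\begin{assump}\label{a:mom}
The kernel $K_\theta$ has a positive Lebesgue density $p_\theta(u\mid w)$ that is continuously differentiable in $\theta$. For some $m\ge2$ with $m>k$, the function $\mathfrak m(\theta)=\|\nabla_\theta\log p_\theta\|_{L^m(P_\theta)}$ is locally bounded on $\Theta$.
\end{assump}

Let $\Theta_n\subset\Theta$ contain a fixed neighbourhood of $\theta_0$. We say that $\Theta_n$ has \textit{polynomial size} if, for some $b$ and all large $n$, it is covered by at most $n^b$ closed cubes in $\Theta$ of side at most $n^{-1/2}$, on each of which $\mathfrak m\le n^b$. Every compact neighbourhood of $\theta_0$ in $\Theta$ has this property.

\begin{thm}\label{thm:mle}
Suppose that Assumptions~\ref{a:marg}, \ref{a:dqm}, \ref{a:ident} and~\ref{a:mom} hold, and let $\Theta_n$ have polynomial size. Then, for every $\delta>0$,
\begin{equation}\label{far}
\sup\{L_n(\theta)/L_n(\theta_0):\theta\in\Theta_n,\ |\theta-\theta_0|\ge\delta\}=o_P(1).
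\end{equation}
With probability tending to one $L_n$ attains its maximum over $\Theta_n$, and every sequence of maximisers satisfies \eqref{eff}.
\end{thm}

Assumption~\ref{a:ident} can be checked without computing $I^*$.

\begin{cor}\label{cor:ex}
Assumptions~\ref{a:marg}, \ref{a:dqm} and~\ref{a:ident} hold in the following models.

{\rm(a)} Any family of copulas $P_\theta=C_\theta$, measurable in $\theta$, that is differentiable in quadratic mean at $\theta_0$ with non-singular Fisher information, and for which $C_{\theta_r}\to C_{\theta_0}$ implies $\theta_r\to\theta_0$.

{\rm(b)} The model $Y=\theta^\top W+\varepsilon$, $\theta\in\rr^k$, where $W$ has a finite non-singular covariance matrix, and $\varepsilon$ is independent of $W$ and has a positive, absolutely continuous density with finite Fisher information for location.
\end{cor}

By part (a), the conditions that make $\theta$ regularly estimable with known margins already yield an efficient rank-based estimator with unknown continuous margins.

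\section{Tied observations}\label{sec4}

We now allow $\psi_j$ to be constant on finitely many maximal open intervals, called \textit{tie intervals}, and to be strictly increasing elsewhere. Equivalently, each observed margin has finitely many atoms. Let $\kappa$ replace every coordinate $u_j$ that lies in a tie interval by the midpoint of this interval, and put $V=\kappa(X)$. Following Hoff (2007), we define the extended rank likelihood by
\[
L_n^{\rm ext}(\theta)=P_\theta^n(R\in D\mid\mathbf W)\big|_{D=D_n},
\]
where $D_n$ is the set of rank matrices that respect all strict inequalities between the observed values.

The paths of Section~\ref{sec2} give the scores $\ee[h^\top\ell+s\mid V]$ for the observed data. The efficient score $\ell_V^*$ is therefore the projection of $\ell$ onto
\[
\cH_V=\{g\in\cT^\perp:\ g\text{ is a function of }V\}.
\]
We put $I_V^*=\ee[\ell_V^*\ell_V^{*\top}]$.

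\begin{assump}\label{a:ties}
(a) Under $P$, the conditional density $p_0(u\mid w)$ exists, is positive and continuously differentiable in $u$, and satisfies
\[
\ee\bigl[(\partial_j\log p_0)^2\mid U_j=v\bigr]\le \frac{C}{v^2(1-v)^2},\qquad 0<v<1,\quad 1\le j\le p .
\]
(b) The matrix $I_V^*$ is non-singular. If $C_{\theta_r}$ converges weakly to a law under which $V$ has the same distribution as under $P$, then $\theta_r\to\theta_0$.
\end{assump}

\begin{thm}\label{thm:ties}
Suppose that Assumptions~\ref{a:marg}, \ref{a:dqm} and~\ref{a:ties} hold. Then the conclusions of Theorems~\ref{thm:lan} and~\ref{thm:bvm} hold with $L_n^{\rm ext}$, $\ell^*_V$ and $I_V^*$ in place of $L_n$, $\ell^*$ and $I^*$. If Assumption~\ref{a:mom} also holds, so does the conclusion of Theorem~\ref{thm:mle}.
\end{thm}

For Gaussian copulas all conditions can be verified, and the maximum may be taken over the whole parameter set.

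\begin{cor}\label{cor:gauss}
Let $P_\theta=\mathcal N_p(0,\Sigma(\theta))$, where $\Sigma(\theta)$ is a positive definite correlation matrix. Suppose that $\Sigma$ is continuously differentiable, that its derivative at $\theta_0$ is injective, and that $\Sigma(\theta_r)\to\Sigma(\theta_0)$ implies $\theta_r\to\theta_0$. Let each observed margin be non-degenerate with finitely many atoms, possibly none.

Then the posterior based on $L_n^{\rm ext}$ satisfies the Bernstein--von Mises theorem with covariance $(I_V^*)^{-1}$, for every prior as in Theorem~\ref{thm:bvm}. With probability tending to one $L_n^{\rm ext}$ attains its maximum over $\Theta$, and every sequence of maximisers is asymptotically efficient.
\end{cor}

\begin{remark}
Our argument for ties uses that the number of atoms is finite. It does not cover margins such as the Poisson distribution. All results concern the exact likelihood and posterior, and we do not study their Monte Carlo approximation.
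\end{remark}

\section{Outline of the proofs}\label{sec5}

\subsection{Local asymptotic normality}
Each smooth rank statistic is asymptotically linear. A function $s$ is orthogonal to all their influence functions exactly when it solves \eqref{weak}. This equation says that $sP$ is the weak derivative of $P$ along the vector field $-(A_1(u_1),\dots,A_p(u_p))$. Since the $j$th component depends on $u_j$ only, a coordinatewise change of variables turns the field into a translation. The conditional laws along the resulting lines are location families with finite Fisher information. This produces marginal transformations with score $s$.

Asymptotically, the full likelihood ratio now splits into two factors. One is a function of the ranks. The other is the likelihood ratio of a marginal transformation, so its conditional expectation given the ranks tends to one. Appendix~\ref{appA} contains the details.

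\subsection{The posterior and the maximiser}
Finitely many smooth rank statistics give tests with Gaussian error bounds, which control $L_n$ away from $\theta_0$. The increments of $L_n^{1/m}$ are bounded in $L^m$ by those of the full likelihood. In Appendix~\ref{appB} we combine these facts with the classical arguments of Le Cam and of Ibragimov and Has'minskii.

\subsection{Ties}
For deterministic group sizes, $L_n^{\rm ext}$ is the likelihood of a coarsening of the ranks, and the preceding arguments apply. Moving the thresholds by $O(n^{-1/2})$ leaves the ranks unchanged, preserves contiguity and spreads each group size over about $\sqrt n$ values. This transfers the results to the random group sizes; see Appendix~\ref{appC}.

\begin{thebibliography}{99}\small
\bibitem{AD} Azadkia, M. and Dette, H. (2026). Kernel estimation of Chatterjee's dependence coefficient. arXiv:2602.14206.
\bibitem{BKRW} Bickel, P. J., Klaassen, C. A. J., Ritov, Y. and Wellner, J. A. (1993). \textit{Efficient and Adaptive Estimation for Semiparametric Models}. Johns Hopkins University Press.
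\bibitem{BR} Bickel, P. J. and Ritov, Y. (1997). Local asymptotic normality of ranks and covariates in transformation models. In \textit{Festschrift for Lucien Le Cam}. Springer.
\bibitem{Bo} Bogachev, V. I. (2010). \textit{Differentiable Measures and the Malliavin Calculus}. American Mathematical Society.
\bibitem{CFT} Chen, X., Fan, Y. and Tsyrennikov, V. (2006). Efficient estimation of semiparametric multivariate copula models. \textit{J. Amer. Statist. Assoc.} 101.
\bibitem{Do} Doksum, K. A. (1987). An extension of partial likelihood methods for proportional hazard models to general transformation models. \textit{Ann. Statist.} 15.
\bibitem{GGR} Genest, C., Ghoudi, K. and Rivest, L.-P. (1995). A semiparametric estimation procedure of dependence parameters in multivariate families of distributions. \textit{Biometrika} 82.
\bibitem{GW} Genest, C. and Werker, B. J. M. (2002). Conditions for the asymptotic semiparametric efficiency of an omnibus estimator of dependence parameters in copula models. In \textit{Distributions with Given Marginals and Statistical Modelling}. Kluwer.
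\bibitem{GWH} Gu, M., Wu, Y. and Huang, B. (2014). Partial marginal likelihood estimation for general transformation models. \textit{J. Multivariate Anal.} 123.
\bibitem{HS} H\'ajek, J. and \v Sid\'ak, Z. (1967). \textit{Theory of Rank Tests}. Academic Press.
\bibitem{HW} Hallin, M. and Werker, B. J. M. (2003). Semi-parametric efficiency, distribution-freeness and invariance. \textit{Bernoulli} 9.
\bibitem{Ho} Hoff, P. D. (2007). Extending the rank likelihood for semiparametric copula estimation. \textit{Ann. Appl. Stat.} 1.
\bibitem{HNW} Hoff, P. D., Niu, X. and Wellner, J. A. (2014). Information bounds for Gaussian copulas. \textit{Bernoulli} 20.
\bibitem{IH} Ibragimov, I. A. and Has'minskii, R. Z. (1981). \textit{Statistical Estimation: Asymptotic Theory}. Springer.
\bibitem{KP} Kalbfleisch, J. D. and Prentice, R. L. (1973). Marginal likelihoods based on Cox's regression and life model. \textit{Biometrika} 60.
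\bibitem{KW} Klaassen, C. A. J. and Wellner, J. A. (1997). Efficient estimation in the bivariate normal copula model: normal margins are least favourable. \textit{Bernoulli} 3.
\bibitem{LY} Le Cam, L. and Yang, G. L. (1988). On the preservation of local asymptotic normality under information loss. \textit{Ann. Statist.} 16.
\bibitem{Mu} Murray, J. S., Dunson, D. B., Carin, L. and Lucas, J. E. (2013). Bayesian Gaussian copula factor models for mixed data. \textit{J. Amer. Statist. Assoc.} 108.
\bibitem{Pe} Pettitt, A. N. (1982). Inference for the linear model using a likelihood based on ranks. \textit{J. Roy. Statist. Soc. B} 44.
\bibitem{RY} Revuz, D. and Yor, M. (1999). \textit{Continuous Martingales and Brownian Motion}, 3rd ed. Springer.
\bibitem{SAW} Segers, J., van den Akker, R. and Werker, B. J. M. (2014). Semiparametric Gaussian copula models: geometry and efficient rank-based estimation. \textit{Ann. Statist.} 42.
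\bibitem{vdV} van der Vaart, A. W. (1998). \textit{Asymptotic Statistics}. Cambridge University Press.
\end{thebibliography}

\appendix

\section{Proofs of the results in Section \ref{sec2}}\label{appA}

Throughout, $c$ and $C$ denote positive constants that may change from line to line. We use the following standard facts (van der Vaart, 1998, Chapter~6, Theorem~7.2 and Lemma~25.14). Let $Q_t$ have score $s$. Its $P$-singular part has mass $o(t^2)$, and $\|Q_t-P-tsP\|_{\rm TV}=o(t)$. The density $\Lambda_n$ of the absolutely continuous part of $Q^n_{1/\sqrt n}$ with respect to $P^n$ satisfies
\begin{equation}\label{fullLAN}
\Lambda_n=\exp(\GG_ns-\|s\|^2/2)+o_P(1),\qquad \ee\Lambda_n\to1 .
\end{equation}
The two sequences of laws are mutually contiguous, and $\GG_ng$ converges to $\mathcal N(\langle g,s\rangle,\|g\|^2)$ under $Q^n_{1/\sqrt n}$. The same holds for $P^n_{\theta_0+h_n/\sqrt n}$ with $s=h^\top\ell$. Any non-negative sequence satisfying \eqref{fullLAN} is uniformly integrable, since its limit law has mean one.

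\subsection{Smooth rank statistics}

For $J\in\cJ$ put $\Psi_J(\theta)=\int J\,dC_\theta$ and
\begin{align*}
S_n(J)&=\frac1n\sum_{i=1}^nJ(W_i,R_{i1}/n,\dots,R_{ip}/n),\\
g_J(x)&=J(x)-\ee J+\sum_{j=1}^p\int\partial_jJ(x')\bigl(\bone\{u_j\le u_j'\}-u_j'\bigr)\,dP(x').
\end{align*}
By Fubini's theorem, the left-hand side of \eqref{weak} equals $\langle s,g_J\rangle$.

\begin{lmm}\label{lem:smooth}
Let $J\in\cJ$.

{\rm(a)} $\sqrt n\{S_n(J)-\ee J\}=\GG_ng_J+o_P(1)$.

{\rm(b)} $P_\theta^n(\sqrt n|S_n(J)-\Psi_J(\theta)|>x)\le Ce^{-cx^2}$ for all $\theta$, $n$ and $x>0$.

{\rm(c)} Under Assumption~\ref{a:dqm}, $\Psi_J$ is differentiable at $\theta_0$ with gradient $\ee[g_J\ell]$.
\end{lmm}

\begin{proof}
We have $R_{ij}/n=\hat F_{j}(U_{ij})$, where $\hat F_j$ is the empirical distribution function. Taylor's formula gives
\[
S_n(J)=\frac1n\sum_iJ(X_i)+\frac1{n^2}\sum_{i,l}\sum_j\partial_jJ(X_i)\bigl(\bone\{U_{lj}\le U_{ij}\}-U_{ij}\bigr)+O_P(1/n).
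\]
The kernel of the double sum is bounded and, for $l\ne i$, has conditional mean zero given $X_i$. Its conditional mean given $X_l$ is the last term of $g_J(X_l)$. The diagonal and the degenerate part are $O_P(1/n)$, which proves (a).

Under $P_\theta^n$, the statistic $S_n(J)$ differs from an average of bounded i.i.d.\ variables with mean $\Psi_J(\theta)$ by at most $C\sum_j\|\hat F_j-F_{\theta,j}\|_\infty$. Hence (b) follows from the inequalities of Hoeffding and of Dvoretzky, Kiefer and Wolfowitz.

For (c), we have $\|P_{\theta_0+h}-P-h^\top\ell P\|_{\rm TV}=o(|h|)$. In particular,
\begin{equation}\label{margexp}
F_{\theta_0+h,j}(v)=v+h^\top\ee[\ell\bone\{U_j\le v\}]+o(|h|)
\end{equation}
uniformly in $v$. Inserting both expansions into
\[
\Psi_J(\theta)=\int J(w,F_{\theta,1}(u_1),\dots,F_{\theta,p}(u_p))\,dP_\theta
\]
gives the assertion.
\end{proof}

\subsection{Construction of marginal transformations}

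The next lemma is the main step. Its second part is the disintegration argument from the theory of differentiable measures (see Bogachev, 2010).

\begin{lmm}\label{lem:flow}
Let $s\in L_0^2$ satisfy \eqref{weak}. There are $\varphi_t\in\cM$, converging uniformly to the identity as $t\downarrow0$, such that $P\circ\varphi_t^{-1}$ has score $s$. Moreover, $\varphi_{t,j}$ fixes the zeros of $A_j$. If $A_j=1$ near a point $\gamma$, then $\varphi_{t,j}(\gamma+t)=\gamma$ for small $t$.
\end{lmm}

\begin{proof}
The function $A_j$ is absolutely continuous, vanishes at $0$ and $1$, and has derivative $\ee[s\mid U_j=\cdot\,]\in L^2(0,1)$. Let $O_j=\{A_j\ne0\}$. For $u$ in a component $I$ of $O_j$ with midpoint $u_I$, put
\[
\lambda_j(u)=u_I,\qquad\tau_j(u)=\int_{u_I}^u\frac{dv}{A_j(v)},\qquad e_j(u)=1 .
\]
For $u\notin O_j$ put $\lambda_j(u)=u$ and $\tau_j(u)=e_j(u)=0$. The map $u\mapsto(\lambda_j(u),\tau_j(u))$ is injective, and $e_j$ is a function of $\lambda_j$. We write $\lambda$, $\tau$ and $e$ for the corresponding random vectors.

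\smallskip
\textit{Step 1: the equation in the new coordinates.}
Since the margins are uniform and $A_j$ is bounded, approximation in $W^{1,1}(0,1)$ extends \eqref{weak} to absolutely continuous, complex-valued factors $J_j$. Fix $b_j\in C^1[0,1]$ and $\omega_j\in\rr$, and let $f_j=b_j(\lambda_j)\exp(\ii\omega_j\tau_j)$. Define
\[
f_{j,r}=b_j\,(1-r|A_j|)_++f_j\,\min\{1,(r|A_j|-1)_+\}.
\]
The compact set $\{|A_j|\ge1/r\}$ meets only finitely many components of $O_j$, so $f_{j,r}$ is absolutely continuous. As $r\to\infty$, it converges boundedly and pointwise to $f_j$. Since $A_j\tau_j'=1$ on $O_j$, we have almost everywhere
\[
|A_jf_{j,r}'-\ii\omega_je_jf_j|\le C(1+|A_j'|)\,\bone\{0<|A_j|\le2/r\},
\]
and the right-hand side tends to zero in $L^1(0,1)$. Taking $J_j=f_{j,r}$ in \eqref{weak} and letting $r\to\infty$ gives
\[
\ee\Bigl[(s+\ii\omega^\top e)\exp(\ii\omega^\top\tau)\,\beta(W)\prod_jb_j(\lambda_j)\Bigr]=0 .
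\]
As $\beta$ and the $b_j$ are arbitrary,
\begin{equation}\label{four1}
\ee\bigl[(s+\ii\omega^\top e)\exp(\ii\omega^\top\tau)\mid W,\lambda\bigr]=0 .
\end{equation}
With a regular conditional distribution and continuity in $\omega$, this holds almost surely for all $\omega\in\rr^p$ at once.

\smallskip
\textit{Step 2: a location family.}
On $\{e=0\}$ the pair $(W,\lambda)$ determines $X$, so \eqref{four1} gives $s=0$ there. On $\{e\ne0\}$ write $\tau=\tau^\perp+\zeta e$ with $\tau^\perp$ orthogonal to $e$. On $\{e=0\}$ put $\tau^\perp=0$ and $\zeta=0$. Let $B=(W,\lambda,\tau^\perp)$. The map $X\mapsto(B,\zeta)$ is a Borel injection, so we may regard $s$ as a function of $(B,\zeta)$.

On $\{e\ne0\}$ take $\omega=\omega^\perp+ae/|e|^2$ in \eqref{four1}, with $\omega^\perp$ orthogonal to $e$. Uniqueness of Fourier transforms in the variable $\omega^\perp$ shows that, almost surely,
\[
\ee\bigl[(s+\ii a)\exp(\ii a\zeta)\mid B\bigr]=0\qquad\text{for all }a\in\rr .
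\]
Thus the conditional law $\nu_B$ of $\zeta$ has distributional derivative $s\nu_B$ on the whole line. This derivative is a finite signed measure, so $\nu_B$ has a density $f_B$. Then $f_B'=sf_B\in L^1(\rr)$, and $f_B$ is absolutely continuous with Fisher information $\ee[s^2\mid B]<\infty$. Consequently $\sqrt{f_B}\in W^{1,2}(\rr)$, with derivative $s\sqrt{f_B}/2$. It follows that
\[
\frac1{t^2}\int\Bigl(\sqrt{f_B(z+t)}-\sqrt{f_B(z)}-\frac t2s\sqrt{f_B(z)}\Bigr)^2dz
\]
is at most $\ee[s^2\mid B]$ and tends to zero as $t\to0$. Let $\tilde Q_t$ be the law of $(B,\zeta-t\bone\{e\ne0\})$. By dominated convergence, $\tilde Q_t$ has score $s$ and $\tilde Q_{-t}$ has score $-s$.

\smallskip
\textit{Step 3: return to the unit cube.}
A translation may leave the range of $\tau_j$, so we modify it near the ends of each component $I$. Let $I_t$ be the set of $u\in I$ for which both $\tau_j(u)+2t$ and $\tau_j(u)-2t$ belong to $\tau_j(I)$. This is an open interval, possibly empty. On $I_t$ put
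\[
\varphi_{t,j}(u)=(\tau_j|_I)^{-1}(\tau_j(u)-t).
\]
Extend this map by linear interpolation to an increasing homeomorphism of $I$, and take the identity if $I_t$ is empty. Outside $O_j$ let $\varphi_{t,j}$ be the identity. Then $\varphi_t\in\cM$. It converges to the identity pointwise, and hence uniformly by monotonicity. It also has the two additional properties in the statement.

Let $E_t$ be the event that some $U_j$ lies in $I\setminus I_t$ for a component $I$ of $O_j$. On $E_t$, one of the points $(B,\zeta\pm2t)$ lies outside the range of $X\mapsto(B,\zeta)$. Hence $P(E_t)$ is at most the sum of the singular masses of $\tilde Q_{2t}$ and $\tilde Q_{-2t}$, which is $o(t^2)$. Outside $E_t$, the point $\varphi_t(X)$ has coordinates $(B,\zeta-t\bone\{e\ne0\})$. In these coordinates $P\circ\varphi_t^{-1}$ is therefore within total variation distance $o(t^2)$, and Hellinger distance $o(t)$, of $\tilde Q_t$. So it has score $s$.
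\end{proof}

\begin{lmm}\label{lem:comp}
Let $\varphi_t\in\cM$ converge uniformly to the identity. If $P\circ\varphi_t^{-1}$ has score $s$ and $Q_t$ has score $g$, then $Q_t\circ\varphi_t^{-1}$ has score $s+g$.
\end{lmm}

\begin{proof}
The map $T_t:f\sqrt{dQ}\mapsto(f\circ\varphi_t^{-1})\sqrt{d(Q\circ\varphi_t^{-1})}$ is a linear isometry. For bounded continuous $f$, dominated convergence and $T_t\sqrt{dP}\to\sqrt{dP}$ give $T_t(f\sqrt{dP})\to f\sqrt{dP}$. By density this holds for all $f\in L^2(P)$. Therefore
\[
T_t\sqrt{dQ_t}=T_t\sqrt{dP}+\frac t2T_t(g\sqrt{dP})+o(t)=\sqrt{dP}+\frac t2(s+g)\sqrt{dP}+o(t).\qedhere
\]
\end{proof}

\subsection{Conditioning the likelihood ratio}

We formulate the next step so that it also applies to ties. Let $\cB_n$ be generated by $\mathbf W$ and a function of $R$. Let $L_n^{\cB}(\theta)$ be the conditional probability, given $\mathbf W$, of the observed value of this function, and put
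\[
Z_n(h)=L^{\cB}_n(\theta_0+h/\sqrt n)/L^{\cB}_n(\theta_0).
\]
For a closed subspace $\cH\subset L^2_0$ consider the following conditions.
\begin{itemize}
\item[(P1)] For every $g\in\cH$, the sequence $\GG_ng$ is asymptotically $\cB_n$-measurable.
\item[(P2)] Every $s$ in a dense subset of $\cH^\perp$ is the score of a path $Q_t$ for which $\sup_{E\in\cB_n}|Q^n_{1/\sqrt n}(E)-P^n(E)|\to0$.
\end{itemize}
Since $\ee(\GG_ng)^2=\|g\|^2$, a diagonal argument shows that the functions $g$ with the property in (P1) form a closed linear space. Let $\ell_\cH$ be the projection of $\ell$ onto $\cH$, let $I_\cH$ be its covariance matrix, and put
\[
Z_n^*(h)=\exp(h^\top\GG_n\ell_\cH-h^\top I_\cH h/2).
\]

\begin{prop}\label{prop:cond}
Suppose that Assumptions~\ref{a:marg} and~\ref{a:dqm}, {\rm(P1)} and {\rm(P2)} hold. If $h_n\to h$, then $Z_n(h_n)=Z_n^*(h)+o_P(1)$, and $Z_n(h_n)$ is uniformly integrable.
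\end{prop}

\begin{proof}
Let $\Lambda_n$ be the density of the absolutely continuous part of $P^n_{\theta_0+h_n/\sqrt n}$. We have $Z_n(h_n)\ge\ee[\Lambda_n\mid\cB_n]$, $\ee Z_n(h_n)\le1$ and $\ee\Lambda_n\to1$. Hence
\begin{equation}\label{condexp}
\ee\bigl|Z_n(h_n)-\ee[\Lambda_n\mid\cB_n]\bigr|\to0,
\end{equation}
and $Z_n(h_n)$ inherits uniform integrability from $\Lambda_n$.

Put $s=h^\top(\ell-\ell_\cH)\in\cH^\perp$ and choose $s_r\to s$ in the dense set of (P2). For fixed $r$, the likelihood ratio $\Lambda_{n,r}$ of the corresponding path satisfies \eqref{fullLAN} with $s_r$, and $\ee[\Lambda_{n,r}\mid\cB_n]\to1$ in $L^1$. Letting $r$ tend to infinity slowly with $n$, we obtain non-negative variables $\Lambda_n'$ with
\[
\Lambda_n'=\exp(\GG_ns-\|s\|^2/2)+o_P(1),\qquad \ee[\Lambda_n'\mid\cB_n]\to1\ \text{ in }L^1 .
\]
In particular, they are uniformly integrable.

By (P1) there are non-negative $\cB_n$-measurable variables $\rho_n=Z_n^*(h)+o_P(1)$. Since $s\perp h^\top\ell_\cH$, \eqref{fullLAN} gives $\Lambda_n-\rho_n\Lambda_n'=o_P(1)$. For fixed $M$, uniform integrability shows that $(\Lambda_n-\rho_n\Lambda_n')\bone\{\rho_n\le M\}\to0$ in $L^1$. Conditioning on $\cB_n$ yields
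\[
(\ee[\Lambda_n\mid\cB_n]-\rho_n)\bone\{\rho_n\le M\}\to0\quad\text{in }L^1 .
\]
The sequence $\rho_n$ is tight, so the assertion follows from \eqref{condexp}.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Let $\cH$ be the closed linear span of $\{g_J:J\in\cJ\}$. Then $\cH^\perp$ is the set of solutions of \eqref{weak}, and $\cH^\perp\subset\cT$ by Lemma~\ref{lem:flow}. By Lemma~\ref{lem:smooth}(a), $\GG_ng$ is asymptotically $\cR_n$-measurable for every $g\in\cH$.

Conversely, let $\GG_ng=\xi_n+o_P(1)$ with $\xi_n$ measurable with respect to $\cR_n$. Let $Q_t=P\circ\varphi_t^{-1}$ have score $s\in\cT$. The variable $\xi_n$ has the same law under $Q^n_{1/\sqrt n}$ as under $P^n$. By contiguity, its limit laws under these two sequences have means $\langle g,s\rangle$ and $0$. Hence $g\perp\cT$. In particular $\cT\subset\cH^\perp$, so $\cT=\cH^\perp$. This proves both assertions.
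\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lan}]
Take $\cB_n=\cR_n$ and $\cH=\cT^\perp$. Theorem~\ref{thm:proj} gives (P1). Condition (P2) holds because $(P\circ\varphi^{-1})^n$ and $P^n$ agree on $\cR_n$ for $\varphi\in\cM$. Since $\log Z_n^*(h)$ is tight, Proposition~\ref{prop:cond} implies \eqref{lan}.
\end{proof}

\section{Proofs of the results in Section \ref{sec3}}\label{appB}

\subsection{From the local expansion to estimators}

We add a third condition to (P1) and (P2).
\begin{itemize}
\item[(P3)] There are $\cB_n$-measurable random vectors $S_n$ and a map $\Psi$ on $\Theta$ such that, for all large $n$, all $\theta$ and all $x>0$,
\[
P_\theta^n(\sqrt n|S_n-\Psi(\theta)|>x)\le Ce^{-cx^2},\qquad|\Psi(\theta)-\Psi(\theta_0)|\ge c\,(|\theta-\theta_0|\wedge1).
\]
\end{itemize}

\begin{prop}\label{prop:est}
Suppose that Assumptions~\ref{a:marg} and~\ref{a:dqm} and {\rm(P1)--(P3)} hold, and that $I_\cH$ is non-singular. Then the conclusion of Theorem~\ref{thm:bvm} holds for $L_n^\cB$, $\ell_\cH$ and $I_\cH$. Under Assumption~\ref{a:mom}, so does the conclusion of Theorem~\ref{thm:mle}.
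\end{prop}

\begin{proof}
Let $E_n=\{\sqrt n|S_n-\Psi(\theta_0)|\le x\}$. By (P3), $P^n(E_n^c)\le Ce^{-cx^2}$, so it suffices to argue on $E_n$ with $x$ fixed. Again by (P3), with $C$ depending on $x$,
\begin{equation}\label{tail}
\ee[Z_n(h)\bone_{E_n}]\le P^n_{\theta_0+h/\sqrt n}(E_n)\le Ce^{-c(|h|^2\wedge n)} .
\end{equation}

\textit{The posterior.} Put $\pi_n(h)=\pi(\theta_0+h/\sqrt n)$, with $\pi=0$ outside $\Theta$. We claim that
\begin{equation}\label{L1}
\int|Z_n(h)\pi_n(h)-Z_n^*(h)\pi(\theta_0)|\,dh=o_P(1).
\end{equation}
Restrict further to the event $\{|\GG_n\ell_\cH|\le x\}$. On this event the integrand tends to zero in $L^1(P^n)$ for every $h$, by Proposition~\ref{prop:cond}. Its expectation is bounded on $\{|h|\le M\}$, so the integral over this ball tends to zero in $L^1(P^n)$.

Choose $\delta\in(0,1)$ such that $\pi$ is bounded on the $\delta$-ball around $\theta_0$. By \eqref{tail},
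\[
\ee\Bigl[\bone_{E_n}\int_{|h|>M}Z_n\pi_n\,dh\Bigr]\le C\int_{|h|>M}e^{-c|h|^2}dh+Cn^{k/2}e^{-c\delta^2n}.
\]
On $\{|\GG_n\ell_\cH|\le x\}$, the integral of $Z_n^*$ over $\{|h|>M\}$ tends to zero uniformly as $M\to\infty$. This proves \eqref{L1}. Since $\int Z_n^*\,dh$ is bounded below by a positive constant, normalisation gives convergence in total variation. The marginal medians then converge as well.

\smallskip
\textit{The maximiser.} Write $p_\theta^n=\prod_ip_\theta(u_i\mid w_i)$. By Scheff\'e's lemma $L_n^\cB$ is continuous in $\theta$. The number $L_n^\cB(\theta)^{1/m}$ is the $L^m(du)$-norm of $(p_\theta^n)^{1/m}$ on the set of samples that produce the observed value. The triangle inequality on each of these sets gives, for $\theta=\theta_0+h/\sqrt n$ and $\theta'=\theta_0+h'/\sqrt n$,
\[
\ee|Z_n(h)^{1/m}-Z_n(h')^{1/m}|^m\le\int|(p_\theta^n)^{1/m}-(p_{\theta'}^n)^{1/m}|^m\,du\,d\mu^n .
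\]
The gradient of $(p_\theta^n)^{1/m}$ with respect to $h$ is $m^{-1}(p_\theta^n)^{1/m}n^{-1/2}\sum_i\nabla_\theta\log p_\theta(x_i)$. Along a segment in $\Theta$, the directional score has mean zero at almost every point, by Fubini's theorem. Minkowski's inequality and the Marcinkiewicz--Zygmund inequality therefore give
\begin{equation}\label{incr}
\|Z_n(h)^{1/m}-Z_n(h')^{1/m}\|_m\le C|h-h'|\sup_{[\theta,\theta']}\mathfrak m .
\end{equation}

We use Kolmogorov's criterion in the following form (Revuz and Yor, 1999, Theorem~I.2.1). Let $\xi$ be a continuous process on a cube in $\rr^k$ of side at most one, with $\|\xi(h)-\xi(h')\|_m\le D|h-h'|$. If $0<a<1-k/m$, its $a$-H\"older seminorm has $L^m$-norm at most $CD$. Suppose also that $\ee|\xi(h)|^m\le\epsilon\le1$ on the cube. Comparison with a grid of mesh $\eta=\epsilon^{1/(2k)}$ gives
\begin{equation}\label{sup}
\bigl\|\sup|\xi|\bigr\|_m\le C(\eta^{-k}\epsilon)^{1/m}+CD\eta^a\le C(1+D)\epsilon^{c}.
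\end{equation}

Apply \eqref{sup} to $\xi=\bone_{E_n}Z_n^{1/m}$, using \eqref{tail} and \eqref{incr}. The set $\{\theta\in\Theta_n:|\theta-\theta_0|\ge\delta\}$ is covered by at most $n^b$ cubes with $D\le Cn^b$ and $\epsilon\le Ce^{-cn}$. This proves \eqref{far}. For small $\delta$, cover $\{M<|h|\le\delta\sqrt n\}$ by unit lattice cubes. On these $D\le C$, and the bounds \eqref{sup} have a sum that tends to zero as $M\to\infty$, uniformly in large $n$. Hence, with probability arbitrarily close to one for large $M$ and $n$, we have $Z_n(h)\le1/2<Z_n(0)$ whenever $|h|>M$ and $\theta_0+h/\sqrt n\in\Theta_n$. On this event a maximiser $\hat h_n$ exists, and all maximisers satisfy $|\hat h_n|\le M$.

By \eqref{incr} and Kolmogorov's criterion, $Z_n^{1/m}$ is asymptotically equicontinuous on $\{|h|\le M\}$. With Proposition~\ref{prop:cond} this gives $\sup_{|h|\le M}|\log Z_n-\log Z_n^*|=o_P(1)$. The function $\log Z_n^*$ is quadratic, with Hessian $-I_\cH$ and tight maximiser $I_\cH^{-1}\GG_n\ell_\cH$. It follows that $\hat h_n=I_\cH^{-1}\GG_n\ell_\cH+o_P(1)$.
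\end{proof}

\subsection{Proof of Theorems~\ref{thm:bvm} and~\ref{thm:mle}}\label{sub:P3}

It remains to verify (P3) for $\cB_n=\cR_n$. If $\ee[g_J\,h^\top\ell]=0$ for all $J\in\cJ$, then $h^\top\ell^*=0$ and so $h=0$. Thus there are $k$ functions $J$ for which the gradients $\ee[g_J\ell]$ are linearly independent. By Lemma~\ref{lem:smooth}(c), the corresponding vector $\Psi$ satisfies $|\Psi(\theta)-\Psi(\theta_0)|\ge c|\theta-\theta_0|$ on some ball $\{|\theta-\theta_0|\le\delta\}$.

Choose a countable family of continuous functions in $\cJ$ that determines laws. We claim that, for some finite subfamily, $\max_J|\Psi_J(\theta)-\Psi_J(\theta_0)|$ is bounded away from zero outside this ball. Otherwise there are $\theta_r$ outside the ball with $\Psi_J(\theta_r)\to\Psi_J(\theta_0)$ for all $J$ in the family. The laws $C_\theta$ have fixed margins and hence are tight. So $C_{\theta_r}\to C_{\theta_0}$, contrary to Assumption~\ref{a:ident}.

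Let $S_n$ and $\Psi$ collect $S_n(J)$ and $\Psi_J$ for all the chosen $J$. Then (P3) holds by Lemma~\ref{lem:smooth}(b), and Proposition~\ref{prop:est} completes the proof. \qed

\subsection{Proof of Corollary~\ref{cor:ex}}

(a) Suppose that $s=h^\top\ell\in\cT$. The margins do not depend on $\theta$, so $A_j=0$ by \eqref{margexp}. Then \eqref{weak} gives $\ee[sJ]=0$ for all $J\in\cJ$. Hence $s=0$, and $h=0$ because the Fisher information is non-singular. Thus $I^*$ is non-singular.

(b) Assumptions~\ref{a:marg} and~\ref{a:dqm} are standard for this model. Let $G$ be the distribution function of $\varepsilon_2-\varepsilon_1$. Its density is positive, bounded and continuous. With $D=W_1-W_2$ and $\beta$ bounded,
\begin{equation}\label{pair}
\ee_\theta[\beta(D)\bone\{Y_1>Y_2\}]=\ee[\beta(D)G(\theta^\top D)],
\end{equation}
where $Y_1,Y_2$ are the responses of two observations. The left-hand side is invariant under $\cM$, and its derivative along a path depends only on the score. So $h^\top\ell\in\cT$ implies $\ee[\beta(D)G'(\theta_0^\top D)h^\top D]=0$ for all $\beta$. This forces $h=0$.

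If $C_{\theta_r}\to C_{\theta_0}$, then \eqref{pair} at $\theta_r$ converges to its value at $\theta_0$ for all bounded continuous $\beta$. A finite limit point $\theta$ of $\theta_r$ satisfies $G(\theta^\top D)=G(\theta_0^\top D)$ almost surely, so $\theta=\theta_0$. Suppose that $|\theta_r|\to\infty$ and $\theta_r/|\theta_r|\to v$ along a subsequence. For $\beta(D)=(v^\top D)_+\wedge1$, the limit of \eqref{pair} is then $\ee\beta(D)>\ee[\beta(D)G(\theta_0^\top D)]$, a contradiction. \qed

\section{Proofs of the results in Section \ref{sec4}}\label{appC}

Let $\Gamma$ be the finite set of pairs $(j,\gamma)$ such that $\gamma\in(0,1)$ is an endpoint of a tie interval of the $j$th coordinate. Put $d=|\Gamma|$ and
\[
\mathcal N_{n,M}=\{N\in\mathbb Z^\Gamma:\ |N_{j\gamma}-n\gamma|\le M\sqrt n\ \text{ for all }(j,\gamma)\in\Gamma\}.
\]
We use the conventions $N_{j0}=0$ and $N_{j1}=n$. Given $N$, we coarsen the $j$th column of $R$ by merging the ranks in $(N_{j\gamma},N_{j\gamma'}]$ for each tie interval $(\gamma,\gamma')$. Let $\cR_n^N$ be generated by $\mathbf W$ and the coarsened ranks, and let $L_n^N$ be their likelihood. Then, almost surely,
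\begin{equation}\label{extN}
L_n^{\rm ext}=L_n^{\hat N},\qquad\hat N_{j\gamma}=\#\{i:U_{ij}\le\gamma\}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:ties}}

Since $\ell_V^*\perp\cT$, Theorem~\ref{thm:proj} provides $\cR_n$-measurable vectors $\tilde\Delta_n=\GG_n\ell_V^*+o_P(1)$. Let $N=N_n\in\mathcal N_{n,M}$ be deterministic. By Lemma~\ref{lem:fixed} below and Propositions~\ref{prop:cond} and~\ref{prop:est}, all the assertions hold for $L_n^{N}$, and we may write them with $\tilde\Delta_n$.

Each assertion says that a sequence of events determined by $(\mathbf W,R,N)$ has probability tending to zero. Since the sequence $N_n$ is arbitrary, the convergence is uniform over $\mathcal N_{n,M}$. By Lemma~\ref{lem:random} below we may substitute $\hat N$ for $N$. The theorem now follows from \eqref{extN}. \qed

\subsection{Auxiliary results for tied observations}

Under Assumption~\ref{a:ties}(a), the function $|\partial_jp_0|$ is integrable on every set where $u_j$ is restricted to a compact subinterval of $(0,1)$. Hence the conditional density of the remaining variables given $U_j=v$ is a locally absolutely continuous function of $v$ with values in $L^1$.

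\begin{lmm}\label{lem:margins}
Suppose that Assumption~\ref{a:ties}{\rm(a)} holds. For all centred $a_1,\dots,a_p\in L^2(0,1)$ there is $s\in\cT$ with $\ee[s\mid U_j]=a_j(U_j)$ for every $j$.
\end{lmm}

\begin{proof}
Put $A_j(v)=\int_0^va_j$ and $s_j=a_j(u_j)+A_j(u_j)\partial_j\log p_0$. By Hardy's inequality $A_j(v)/\{v(1-v)\}$ is square integrable, so $s_j\in L^2(P)$.

For $J\in\cJ$, the function $v\mapsto A_j(v)\ee[J\mid U_j=v]$ is locally absolutely continuous and vanishes at both ends of $(0,1)$. Its derivative is the integrable function $\ee[s_jJ+A_j\partial_jJ\mid U_j=v]$. Integrating over $v$ and summing over $j$, we see that $s=\sum_js_j$ satisfies the identity in \eqref{weak} with these $A_j$. Taking $J=J_l(u_l)$ shows that $\ee[s\mid U_l]=a_l(U_l)$. So the $A_j$ are the functions associated with $s$ in Theorem~\ref{thm:proj}, and $s\in\cT$.
\end{proof}

\begin{lmm}\label{lem:fixed}
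Suppose that Assumptions~\ref{a:marg}, \ref{a:dqm} and~\ref{a:ties} hold, and let $N=N_n\in\mathcal N_{n,M}$ be deterministic. Then {\rm(P1)--(P3)} hold for $\cB_n=\cR_n^N$ and $\cH=\cH_V$.
\end{lmm}

\begin{proof}
Let $\cJ_V$ be the class of functions
\[
J=J^\circ\prod_{j\in S}\bone\{u_j\le\gamma_j\},\qquad J^\circ=\beta(w)\prod_{j\notin S}J_j(u_j).
\]
Here $S\subset\{1,\dots,p\}$, $(j,\gamma_j)\in\Gamma$, $\beta$ is bounded, and $J_j\in C^2[0,1]$ is constant near the closure of each tie interval. Linear combinations of these functions are dense among the square integrable functions of $V$. Define $S_n(J)$ as before, but with the factors $\bone\{R_{ij}\le N_{j\gamma_j}\}$ for $j\in S$. This statistic is $\cR_n^N$-measurable for large $n$.

\smallskip
\textit{Step 1: the analogue of Lemma~\ref{lem:smooth}.}
Put $\Xi(v)=\ee[J^\circ\prod_{j\in S}\bone\{U_j\le v_j\}]$. By the $L^1$-continuity of the conditional densities, $\Xi$ is continuously differentiable. Define $g_J$ as before, but with the $j$th summand replaced, for $j\in S$, by
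\[
-\partial_j\Xi(\gamma)\bigl(\bone\{u_j\le\gamma_j\}-\gamma_j\bigr).
\]
Then $g_J$ is a function of $V$, and $g_J-J$ is a sum of functions of single coordinates $u_j$.

Let $\hat\gamma_j$ be the order statistic of rank $N_{j\gamma_j}$ in the $j$th coordinate, so that $\bone\{R_{ij}\le N_{j\gamma_j}\}=\bone\{U_{ij}\le\hat\gamma_j\}$. The functions $J^\circ\prod_{j\in S}\bone\{u_j\le v_j\}$ form a Donsker class. Asymptotic equicontinuity gives
\begin{align*}
\frac1n\sum_iJ^\circ(X_i)\prod_{j\in S}\bone\{U_{ij}\le\hat\gamma_j\}&=\frac1n\sum_iJ(X_i)+\Xi(\hat\gamma)-\Xi(\gamma)+o_P(n^{-1/2}),\\
\hat\gamma_j-\gamma_j&=N_{j\gamma_j}/n-\hat F_j(\gamma_j)+o_P(n^{-1/2}).
\end{align*}
We expand the smooth factors as in Lemma~\ref{lem:smooth}. In the first-order terms, replacing $\hat\gamma$ by $\gamma$ costs $O_P(1/n)$. Altogether,
\begin{equation}\label{linV}
\sqrt n\{S_n(J)-c_n\}=\GG_ng_J+o_P(1)
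\end{equation}
for deterministic numbers $c_n$.

Under $P_\theta^n$, the indicators $\bone\{R_{ij}\le N_{j\gamma}\}$ and $\bone\{F_{\theta,j}(U_{ij})\le\gamma\}$ differ for at most $M\sqrt n+n\|\hat F_j-F_{\theta,j}\|_\infty$ indices $i$. So Lemma~\ref{lem:smooth}(b) remains true, with constants depending on $M$. By \eqref{margexp},
\[
F_{\theta_0+h,j}^{-1}(\gamma)=\gamma-h^\top\ee[\ell\bone\{U_j\le\gamma\}]+o(|h|).
\]
Together with the differentiability of $\Xi$, this shows that Lemma~\ref{lem:smooth}(c) remains true as well.

\smallskip
\textit{Step 2: conditions {\rm(P1)} and {\rm(P3)}.}
By \eqref{linV} and Theorem~\ref{thm:proj}(b), each $g_J$ belongs to $\cH_V$. Let $f\in\cH_V$ be orthogonal to all of them. By Lemma~\ref{lem:margins} there is $s\in\cT$ with $\ee[f-s\mid U_j]=0$ for all $j$. Then
\[
\langle f-s,J\rangle=\langle f-s,g_J\rangle=0\qquad\text{for all }J\in\cJ_V .
\]
Hence $f=\ee[s\mid V]$ and $\|f\|^2=\langle f,s\rangle=0$. So the $g_J$ span a dense subspace of $\cH_V$, and (P1) follows from \eqref{linV}.

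Condition (P3) now follows as in Section~\ref{sub:P3}, from Step~1 and Assumption~\ref{a:ties}(b). We use a countable family in $\cJ_V$, with continuous $\beta$, that determines the law of $V$ among laws with uniform margins. Its members are almost surely continuous under every weak limit of the laws $C_\theta$.

\smallskip
\textit{Step 3: condition {\rm(P2)}.}
The space $\cH_V^\perp$ is the closure of $\cT+\{g:\ee[g\mid V]=0\}$. Define $V^\delta$ like $V$, with each tie interval $(\gamma,\gamma')$ shrunk to $(\gamma+\delta,\gamma'-\delta)$. Let $E_\delta$ be the event that no $U_j$ lies in one of the removed parts. For bounded $g$ we have, on $E_\delta$,
\[
\ee[g\mid V^\delta]=\ee[g\bone_{E_\delta}\mid V]/P(E_\delta\mid V).
\]
Since $P(E_\delta)\to1$ as $\delta\downarrow0$, it follows that $\ee[g\mid V^\delta]\to\ee[g\mid V]$ in $L^2$. It is therefore enough to treat $s+g$, where $s\in\cT$, $g$ is bounded and $\ee[g\mid V^\delta]=0$ for some $\delta>0$.

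Let $\varphi_t$ be given by Lemma~\ref{lem:flow} and put $Q_t'=(1+tg)P$. By Lemma~\ref{lem:comp}, $Q_t=Q'_t\circ\varphi_t^{-1}$ has score $s+g$. The pair $(\mathbf W,R)$ has the same law under $Q_t^n$ as under $(Q_t')^n$. The sample $V_1^\delta,\dots,V_n^\delta$ has the same law under $(Q_t')^n$ as under $P^n$. Consider the event that
\[
N_{j\gamma}\le\#\{i:U_{ij}\le\gamma+\delta\},\qquad\#\{i:U_{ij}<\gamma'-\delta\}\le N_{j\gamma'}
\]
for all tie intervals. It is determined by this sample, and its probability tends to one. On it, observations tied in $V^\delta$ have merged ranks, so the sample determines the coarsened ranks. This proves (P2).
\end{proof}

\begin{lmm}\label{lem:random}
Suppose that Assumption~\ref{a:ties}{\rm(a)} holds. Let $\mathcal E_n$ be measurable sets such that, for every $M$,
\[
\epsilon_n(M):=\max_{N\in\mathcal N_{n,M}}P^n\{(\mathbf W,R,N)\in\mathcal E_n\}\to0 .
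\]
Then $P^n\{(\mathbf W,R,\hat N)\in\mathcal E_n\}\to0$.
\end{lmm}

\begin{proof}
For $t\in(0,1)^\Gamma$ put
\[
\hat N^t_{j\gamma}=\#\{i:U_{ij}\le\gamma+t_{j\gamma}/\sqrt n\},\qquad\alpha_n(t)=P^n\{(\mathbf W,R,\hat N^t)\in\mathcal E_n\}.
\]
By Chebyshev's inequality, $\hat N^t\notin\mathcal N_{n,M}$ has probability at most $d/(M-1)^2$. For large $n$, the spacing of the $j$th coordinate that contains $\gamma+t_{j\gamma}/\sqrt n$ is longer than $K/n$ with probability at most $2e^{-K/2}$.

Fix the sample and a vector $N$. The set of $t$ for which $\hat N^t=N$ and all $d$ of these spacings are at most $K/n$ has Lebesgue measure at most $(K/\sqrt n)^d$. Therefore
\[
\int\alpha_n(t)\,dt\le\frac d{(M-1)^2}+2de^{-K/2}+\Bigl(\frac K{\sqrt n}\Bigr)^d(2M\sqrt n+1)^d\epsilon_n(M).
\]
Letting first $n$ and then $K$ and $M$ tend to infinity gives $\int\alpha_n\,dt\to0$. So every subsequence has a further subsequence along which $\alpha_n(t)\to0$ for some fixed $t$.

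For each $(j,\gamma)\in\Gamma$ choose a smooth function that equals one near $\gamma$ and has compact support in $(0,1)$, with disjoint supports for the same $j$. By Lemma~\ref{lem:margins}, it is the function $A_j$ of a score in $\cT$ whose other functions $A_l$ vanish. Take the corresponding map of Lemma~\ref{lem:flow} at time $t_{j\gamma}/\sqrt n$, and let $\varphi^{(n)}$ be the composition of these $d$ maps. By Lemma~\ref{lem:comp}, $P^n$ is contiguous to $(P\circ(\varphi^{(n)})^{-1})^n$.

For large $n$, applying $\varphi^{(n)}$ to the sample turns $(\mathbf W,R,\hat N)$ into $(\mathbf W,R,\hat N^t)$. So $\alpha_n(t)$ is the probability of $\{(\mathbf W,R,\hat N)\in\mathcal E_n\}$ under the transformed law. By contiguity, its probability under $P^n$ tends to zero along the further subsequence. This proves the lemma.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:gauss}}

Assumptions~\ref{a:marg}, \ref{a:dqm} and~\ref{a:mom} hold for the normal family, the last one for every $m$. Let $\Omega=\Sigma(\theta_0)^{-1}$ and $y_j=\Phi^{-1}(u_j)$, where $\Phi$ is the standard normal distribution function. Then
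\[
\partial_j\log p_0=\{y_j-(\Omega y)_j\}/\Phi'(y_j).
\]
The numerator is independent of $y_j$ and has mean zero and variance $\Omega_{jj}-1$. Since $\Phi'(\Phi^{-1}(v))\ge cv(1-v)$, Assumption~\ref{a:ties}(a) holds.

The margins are non-degenerate. So for each pair $j\ne l$, the class $\cJ_V$ contains a product $J$ of two non-increasing, non-constant functions of $u_j$ and $u_l$. The derivative of the bivariate normal distribution function with respect to the correlation is the bivariate normal density. Hence $\Psi_J$ is a function of $\Sigma_{jl}$ with a strictly positive derivative. If $h^\top\ell_V^*=0$, then all $\Psi_J$ have derivative zero in the direction $h$. So does $\Sigma$, and thus $h=0$. Likewise, convergence of these $\Psi_J(\theta_r)$ to $\Psi_J(\theta_0)$ gives $\Sigma(\theta_r)\to\Sigma(\theta_0)$ and $\theta_r\to\theta_0$. This verifies Assumption~\ref{a:ties}(b).

Theorem~\ref{thm:ties} now gives the assertions for the posterior and for the maximiser over a compact neighbourhood of $\theta_0$. It remains to show, for every $\delta>0$, that
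\begin{equation}\label{glob}
\sup_{|\Sigma-\Sigma(\theta_0)|\ge\delta}L_n^{\rm ext}(\Sigma)/L_n^{\rm ext}(\Sigma(\theta_0))=o_P(1),
\end{equation}
where the supremum runs over all positive definite correlation matrices. We work in the model parametrised by the off-diagonal entries of $\Sigma$. Let $\lambda(\Sigma)$ be the smallest eigenvalue. Then $\mathfrak m\le C/\lambda$, so $\{\lambda\ge n^{-A}\}$ has polynomial size for every $A\ge1$. On this set \eqref{glob} follows from \eqref{far}, as extended by Theorem~\ref{thm:ties}.

Now let $\lambda<n^{-A}$, with unit eigenvector $v$. Choose $\sigma\in\{-1,1\}^p$ with $\sigma_jv_j\ge0$ for all $j$, and an index $l$ with $|v_l|\ge p^{-1/2}$. If $D\sim\mathcal N_p(0,2\Sigma)$ has sign vector $\sigma$, then $|D_l|\le\sqrt p\,|v^\top D|$. Since $v^\top D$ has variance $2\lambda$, this event has probability at most
\[
\mathbb P(|D_l|\le\sqrt p\,\lambda^{1/4})+\mathbb P(|v^\top D|>\lambda^{1/4})\le C\lambda^{1/4}.
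\]
Under $P$, each strict sign vector of the difference of two observed vectors has positive probability. So, with probability tending to one, every $\sigma$ occurs for at least $cn$ of the disjoint pairs $(2i-1,2i)$. All rank matrices in $D_n$ respect these inequalities. Hence, if $A$ is large enough,
\[
\sup_{\lambda(\Sigma)<n^{-A}}L_n^{\rm ext}(\Sigma)\le(Cn^{-A/4})^{cn}\le n^{-(p+1)n}
\]
for large $n$. On the other hand, there are $(n!)^p$ rank matrices. Therefore
\[
L_n^{\rm ext}(\Sigma(\theta_0))\ge L_n(\Sigma(\theta_0))\ge n^{-1}(n!)^{-p}
\]
with probability at least $1-1/n$. This proves \eqref{glob} and the corollary. \qed

\end{document}
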